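# Generalized power sums and the pointwise ergodic theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** By theorems of Bourgain, Wierdl and Nair, ergodic averages along a polynomial, sampled at the integers or at the primes, converge almost everywhere. We show that the same is true along every integer sequence built from the functions $\alpha n^c$, $\alpha\in\mathbb R$, $c\ge0$, by addition, multiplication and taking the integer part. The result holds in $L^p$ for all $p>1$, together with the maximal inequality, and needs no Diophantine condition. We also prove an equidistribution theorem, with polynomial bounds, for sequences with real exponents on nilmanifolds.

## 0. Introduction

Let $(X,\mu,T)$ be an invertible probability preserving system. For a point $x$ and a measurable set $U$, consider the set of returns $R_U(x)=\{n:T^nx\in U\}$. One wants to know how often a given arithmetic sequence visits this set. Write $p_n$ for the $n$-th prime. For polynomials the basic result is the following.

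**Theorem 0.1.** ([Bo], [W], [N]) *If $a\in\mathbb Z[n]$, $p>1$ and $f\in L^p(X)$, then the averages*
$$\frac1N\sum_{n\le N}f(T^{a(n)}x)\qquad\text{and}\qquad\frac1N\sum_{n\le N}f(T^{a(p_n)}x)\tag{0.1}$$
*converge almost everywhere.*

Nilsystems lead to a larger class of sequences. The coordinates of their orbits are generalized polynomials, which also involve the integer part $[\,\cdot\,]$ (see [BL1]). Bergelson and Leibman [BL2] showed that generalized polynomials turn into ordinary ones on suitable sets of finite sums, and deduced that nilsystems are IP$^*_r$-recurrent. It is natural to ask how far the likeness between bracket expressions and polynomials extends in arbitrary systems.

The mean ergodic theorem along generalized polynomials is in [BL1]; for recent work on norm convergence see [L]. Pointwise results are available for a single outer bracket: for $[P(n)]$ with $P$ a real polynomial [Bo], for $[n^c]$ and other Hardy sequences [BKQW], and for certain fractional powers of primes [BDDS]. Daskalakis [D] treated $n[n\sqrt k]$, $k$ rational, for $p\ge2$, and asked about other bracket polynomials and about $p<2$.

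Our goal is to prove Theorem 0.1 for all sequences that can be written with real powers and brackets. A *power sum* is a finite sum $\sum\alpha_cn^c$ with real coefficients and real exponents $c\ge0$. A *generalized power sum* is a sequence obtained from power sums by addition, multiplication and taking the integer part. Examples are
$$[n^{c}]^2,\qquad[n^{\sqrt2}]\,[n^{\pi}],\qquad\big[\alpha n^{1/3}[\beta n^{5/2}]\big]\,[\gamma n],$$
and all generalized polynomials.

**Theorem 0.2.** *Let $a$ be an integer-valued generalized power sum and let $1<p<\infty$. For any system and any $f\in L^p(X)$, both averages (0.1) converge almost everywhere and in $L^p$. Their maximal functions have $L^p$ norm at most $C(a,p)\|f\|_p$.*

In particular, for almost every $x$ the set $\{n:a(n)\in R_U(x)\}$ has a density both in the integers and in the primes. The range $p>1$ is sharp, already for $a(n)=n^2$ [BM].

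The proof uses the following extension of a theorem of Green and Tao [GT]. Qualitative results for Hardy sequences generated by commuting translations are in [F] and [R]. We need noncommuting translations and polynomial bounds.

**Theorem 0.3.** (Cf. Theorem 1.1 below.) *Let $G/\Gamma$ be a nilmanifold and let $g(n)=\exp(\sum_cn^cX_c)$, where $c$ runs over a fixed finite subset of $(0,\infty)$ and $|X_c|\le H$, $H\ge2$. Either $(g(n)\Gamma)_{n\le N}$ is equidistributed up to error $1/H$, or there is a nontrivial horizontal character $\eta$ of height $H^{O(1)}$ such that $\eta\circ g$ differs from an integer polynomial by a power sum that is $O(H^{O(1)})$ on $[1,N]$.*

We do not compute the major arcs of the exponential sums $\sum e(\xi a(n))$. We show instead that, up to an error $\delta$, they depend only on the quantities $N^c(\alpha+\beta\xi)$, where $\alpha,\beta$ are integer polynomials of height $\delta^{-O(1)}$ in finitely many fixed real numbers. Such numbers have only boundedly many essentially different orders of magnitude. This fact replaces the separation and periodicity of rational frequencies in Bourgain's argument.

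Theorem 0.2 concerns one transformation and one function, and we do not allow real powers to be applied to bracket expressions. We also leave open the question of polynomial IP$^*_r$-recurrence in arbitrary measure preserving systems.

In Section 1 we prove Theorem 0.3 and its analogue for sieve weights, and in Section 2 we apply them to exponential sums. Sections 3 and 4 contain the $L^2$ and $L^p$ estimates. Theorem 0.2 is deduced in Section 5.

## 1. A power sequence on a nilmanifold is equidistributed unless a character obstructs it

We write $e(x)=e^{2\pi ix}$, $\|x\|=\operatorname{dist}(x,\mathbb Z)$ and $\lg=\log_2$, and $\mathbb E_P$ denotes the average over $P$.

Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$ and a right-invariant metric. A Malcev basis identifies its Lie algebra $\mathfrak g$ with $\mathbb R^d$. A *power sequence* is $g(n)=\exp(\sum_{c\in\mathcal C}n^cX_c)$ with $\mathcal C\subset(0,\infty)$ finite. Its *size* at scale $N$ is $\max_cN^c|X_c|$. Implied constants may depend on $G,\Gamma,\mathcal C$.

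A connected subgroup is *$H$-rational* if its Lie algebra is spanned by integer vectors of norm at most $H$. A point $\exp(Y)\Gamma$, or a polynomial sequence $\exp(\sum n^jY_j)$, is $H$-rational if $Y$, or the $Y_j$, are rational with a common denominator at most $H$. We freely use the following facts from [GT, Appendix A]. If $G',x,\gamma$ are $H$-rational, then $G'x$ is a nilmanifold with an $H^{O(1)}$-rational Malcev basis, and $\gamma(n)x$ is a sequence of $H^{O(1)}$-rational points with period $H^{O(1)}$. Left translation by $\exp X$ has Lipschitz constant $(2+|X|)^{O(1)}$.

Fix a scale $N$ and a sequence $g$ in a rational subgroup $G'$.

* A *character* of $G'$ of height at most $M$ is a linear form $\eta$ with integer coefficients of modulus at most $M$ that vanishes on $[\mathfrak g',\mathfrak g']$ but not on $\mathfrak g'$. We write $\eta(g)=\eta(\log g)$.
* A power sum is *$M$-major* if, up to a constant, it equals $\phi+\psi$ with $\psi\in\mathbb Z[n]$ and $\phi$ of size at most $M$. We obtain $\psi$ by rounding coefficients.
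* $g$ is *$M$-irrational* in $G'$ if $\eta\circ g$ is $M$-major for no character of height at most $M$.
* $g$ is *$H$-equidistributed* in $G'$ if $|\mathbb E_{n\in P}F(g(n)x)-\int_{G'x}F|\le1/H$ for all $H$-rational points $x$, all progressions $P\subset[1,N]$ with $|P|\ge N/H$, and all $F$ of Lipschitz norm at most 1.

If $\eta\circ g=\phi+\psi$, choose a rational $X\in\mathfrak g'$ of polynomially bounded height with $\eta(X)=1$. As in [GT], we can then *split* $g$:
$$g=\exp(\phi X)\,g^*\exp(\psi X),\qquad g^*\text{ takes values in }G'\cap\ker\eta.\tag{1.1}$$

**Theorem 1.1.** *There is $C$ with the following property. Let $H\ge2$, and let $g$ be a power sequence in an $H$-rational subgroup $G'$ with coefficients of norm at most $H$. If $g$ is $H^C$-irrational in $G'$, then it is $H$-equidistributed in $G'$.*

For polynomial sequences of bounded degree, with arbitrary coefficients and constant term, this is [GT, Theorem 2.9] applied to subprogressions and to the nilmanifolds $G'x$. We reduce to that case by repeatedly replacing a part of $g$ by a polynomial sequence with the same distribution. The use of Taylor polynomials on short intervals comes from [F].

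**Proof.** If $N\le H^{O(1)}$, then $g$ has size $H^{O(1)}$ and there is nothing to prove. So let $N$ exceed a large power of $H$.

Let $\mathfrak g_i$ be the lower central series, and let $i(c)$ be the least number of elements of $\mathcal C\cup\{1\}$ with sum $c$. Call a power sequence *admissible* if its coefficient at each $n^c$ lies in $\mathfrak g_{i(c)}$. Admissible sequences form a group and involve a fixed finite set of exponents. The splitting (1.1) preserves admissibility if $X$ is taken in the deepest $\mathfrak g'\cap\mathfrak g_i$ on which $\eta\ne0$.

Say that $h$ has *type $R$* if $h=u\mathbf p$, where $u,\mathbf p$ are admissible sequences in $G'$, $u$ has size at most $R$, and $\mathbf p$ is polynomial. Thus $g$ has type $N^K$ for a constant $K$.

*Claim.* For every $A$ there is $\kappa>0$ such that the following holds. Let $h$ have type $R$, with $H^{2/\kappa}\le R\le N^K$. Then there are $M\in[R^\kappa,R^{1/2}]$, an $M$-rational $G''\subset G'$, and admissible sequences in $G'$
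$$h=\epsilon h'\gamma,\qquad h_1=\epsilon\mathbf p'\gamma.$$
Here $\epsilon$ has size at most $M$, $\gamma$ is $M$-rational, $h'$ and $\mathbf p'$ lie in $G''$, and $\mathbf p'$ is polynomial and $M^A$-irrational in $G''$. Moreover, the averages in the definition of $H$-equidistribution differ by at most $M^{-2}$ for $h$ and $h_1$.

To prove the claim, choose $\kappa=\theta_0<\theta_1<\dots<\theta_{d+1}$, each sufficiently small in terms of $A$ and the next one. Put $M_l=R^{\theta_l}$. We construct admissible factorizations $h=\epsilon_l\,u_l\mathbf p_l\,\gamma_l$ in which $\epsilon_l$ has size at most $M_l$, $\gamma_l$ is $M_l$-rational, $u_l$ has size $R^{O(1)}$, and $\mathbf p_l$ is polynomial. The sequences $u_l,\mathbf p_l$ lie in an $M_l$-rational subgroup $G_l$ of codimension $l$ in $G'$. For $l=0$ we take $h=u\mathbf p$.

Given the $l$-th factorization, put $M=M_l$ and $\rho=R^{-\theta_{l+1}/C_1}$, where $C_1$ is large in terms of $G,\mathcal C$. A *window* is an interval $(n_0,n_0+\rho N]$ with an integer $n_0\in[\rho^{1/2}N,N]$. Note that $\rho N\ge N^{1/2}$. Replace $\log u_l$ by its Taylor polynomial at $n_0$, of degree $D=O(1/\theta_{l+1})$. This moves $u_l\mathbf p_l$ by at most $1/R$ on the window and gives a polynomial sequence in $n-n_0$. Let $A'\ge A$ be large in terms of $D$.

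Suppose first that on every window this polynomial sequence is $M^{A'}$-irrational in $G_l$ at scale $\rho N$. By a union bound there is $Y\in\log G_l$ with $\|\eta(Y)\|\ge M^{-O(A')}$ for all characters of $G_l$ of height at most $M^{A'}$. Then $\mathbf p'(n)=\exp(nY)$ is also $M^{A'}$-irrational, on every window and at scale $N$.

Cut a progression along windows and along residue classes modulo the period of $\gamma_l(n)x$, discarding $n\le\rho^{1/2}N$ and the two end pieces. On a window $\epsilon_l$ varies by $M^{O(1)}\rho^{1/2}$. By the polynomial case, both $u_l\mathbf p_l$ and $\mathbf p'$ are equidistributed on each piece, with error as small a power of $M$ as we wish. The claim follows with $G''=G_l$.

Otherwise there are a window and a character $\eta$ of height at most $M^{A'}$ for which the Taylor coefficients $b_j$ of $\eta(u_l\mathbf p_l)$ at $n_0$ satisfy
$$\|b_j\|\le M^{A'}(\rho N)^{-j},\qquad1\le j\le D.$$
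Let $\sum\alpha_cn^c$ be the part of $\eta(u_l\mathbf p_l)$ with noninteger exponents, of which there are at most $k'=O(1)$. It has size $R^{O(1)}$. So there is $k=O(1)$, independent of $D$, such that for $k<j\le k+k'$ we have
$$b_j=\sum_c\binom cj\alpha_cn_0^{c-j}\qquad\text{and}\qquad|b_j|<\tfrac12.$$
After its rows and columns are rescaled, the matrix $\binom cj$ is row equivalent to a Vandermonde matrix. Hence $|\alpha_c|N^c\ll M^{A'}\rho^{-O(1)}$.

It follows that the $j$-th Taylor coefficient at $n_0$ of the polynomial part is within $O(M^{A'}\rho^{-O(1)}N^{-j})$ of an integer. Re-expanding at 0 gives the same for its ordinary coefficients. Thus $\eta(u_l\mathbf p_l)=\phi+\psi$ is $O(M^{A'}\rho^{-O(1)})$-major, and the exponent of $\rho$ is independent of $D$.

Let $\psi'=\eta(u_l)-\phi=\psi-\eta(\mathbf p_l)$. This is a polynomial of size $R^{O(1)}$. With $X$ as above, put
$$\epsilon_{l+1}=\epsilon_l\exp(\phi X),\qquad u_{l+1}=\exp(-\phi X)\,u_l\exp(-\psi'X),$$
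$$\mathbf p_{l+1}=\exp(\psi'X)\,\mathbf p_l\exp(-\psi X),\qquad\gamma_{l+1}=\exp(\psi X)\gamma_l.$$
Both middle factors lie in $G_{l+1}=G_l\cap\ker\eta$. The new heights, and the size of $\epsilon_{l+1}$, are $(M^{A'}/\rho)^{O(1)}\le M_{l+1}$. The process stops after at most $d$ steps, which proves the claim.

Now apply the claim repeatedly, starting from $g$. We reach a sequence $h=\epsilon\mathbf p$ of type $M_*$ with $H^2\le M_*<H^{2/\kappa}$, and the accumulated error is at most $2M_*^{-2}\le1/(2H)$.

Suppose $\mathbf p$ is $M_*^{A_0}$-irrational in $G'$, for a suitable constant $A_0$ independent of $A$. Freezing $\epsilon$ on short intervals shows that $h$ is $2H$-equidistributed. Hence $g$ is $H$-equidistributed.

Otherwise $\eta\circ h$ is $M_*^{O(1)}$-major for a character $\eta$ of $G'$ of height at most $M_*^{A_0}$. Go back through the applications of the claim. If $\eta\circ h_1$ is $M_*^{O(1)}$-major, then $Q\eta\circ\mathbf p'$ is $M^{O(1)}$-major for some integer $1\le Q\le M$. For large $A$ this forces $\eta$ to vanish on $G''$. So $\eta$ takes the same values on the old sequence and on the new one. Therefore $\eta\circ g=\eta\circ h$ is $H^{O(1)}$-major. ∎

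Splitting at most $d$ times, we obtain:

**Corollary 1.2.** *Let $g$ have coefficients of norm at most $M_0\ge2$, and let $A>0$. There are $M\in[M_0,M_0^{O_A(1)}]$ and a factorization $g=\epsilon g'\gamma$ in which $\epsilon$ has size at most $M$, $\gamma$ is $M$-rational, and $g'$ is $M^A$-equidistributed in an $M$-rational subgroup.*

We turn to the primes. Put $\Lambda_q(n)=\frac q{\varphi(q)}1_{(n,q)=1}$, let $\Pi(z)$ be the product of the primes below $z$, and set
$$z(n)=\exp(\log^{1/10}n),\qquad\Lambda^\sharp(n)=\Lambda_{\Pi(z(n))}(n).$$
By [MSTT, Theorem 1.1(ii)], the von Mangoldt function $\Lambda$ satisfies
$$\sum_{n\in P}(\Lambda-\Lambda_{\Pi(z(Y))})(n)F(\mathbf p(n)\Gamma)\ll_AY^{2/3}\log^{-A}Y$$
for every $A$ and every fixed Lipschitz $F$. This is uniform in progressions $P\subset(Y,Y+Y^{2/3}]$ and in polynomial sequences $\mathbf p$ of bounded degree.

On such an interval a power sequence with bounded coefficients is within $O(1/Y)$ of a polynomial sequence of bounded degree. Also, $\Pi(z(n))$ changes at most $z(N)$ times on $[1,N]$. Hence
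$$\frac1N\sum_{n\in P}(\Lambda-\Lambda^\sharp)(n)F(g_1g(n)g_2\Gamma)\ll_A\log^{-A}N,\tag{1.2}$$
uniformly in progressions $P\subset[1,N]$, in bounded $g_1,g_2\in G$, and in $g$ with bounded coefficients.

From now on $w$ denotes either 1 or $\Lambda^\sharp$, and $w_Q$ denotes 1 or $\Lambda_Q$ accordingly.

**Proposition 1.3.** *There is $C$ such that, if $g$ is as in Theorem 1.1, $g$ is $H^C$-irrational in $G'$, and $\lg N\ge(2\lg H)^C$, then*
$$\mathbb E_{n\in P}\,w(n)F(g(n)x)=w_Q(b)\int_{G'x}F+O(1/H).$$
*Here $x,F,P$ are as in the definition of $H$-equidistribution, and $P$ consists of consecutive elements of the class $b\bmod Q$.*

**Proof.** Only $w=\Lambda^\sharp$ needs proof. Put $f(n)=1_P(n)F(g(n)x)$ and $S(v)=\frac1N\sum_{n\le N}v(n)f(n)$.

Let $H\le M_0\le\exp(O(\log^{1/5}N))$. Corollary 1.2 gives $M\in[M_0,M_0^{O(1)}]$ and a common multiple $Q_M\le M^{O(1)}$ of $Q$ and of the period of $\gamma(n)x$. Freezing $\epsilon$ on short intervals and using the equidistribution of $g'$, we get
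$$\frac1N\sum_{n\in J}v(n)f(n)\Big(1_{m\mid n}-\frac1m\Big)\ll M^{-4}.\tag{1.3}$$
This holds for all intervals $J\subset[1,N]$, all $m\le M^4$ coprime to $Q_M$, and all $Q_M$-periodic $v$ with $|v|\le1$.

First let $z=z(N)$ and $M_0=z^{\log z}$, and put $q=(Q_M,\Pi(z^{1/2}))$. Discard $n\le N^{1/2}$. On each of the at most $z$ intervals where $\Pi(z(n))$ is constant, write it as $qq_1q_2$. Here $q_1$ is coprime to $Q_M$, and $q_2$ is composed of primes at least $z^{1/2}$ that divide $Q_M$. Dropping the factor $\Lambda_{q_2}$ costs $O(z^{-1/3})$ in the mean.

By the fundamental lemma of the sieve [IK, Lemma 6.3], we can replace $1_{(n,q_1)=1}$, at the same cost, by $\sum\lambda_m1_{m\mid n}$. The sum runs over $m\mid q_1$, $m\le M_0$, and
$$|\lambda_m|\le1,\qquad\sum\frac{\lambda_m}m=(1+O(1/z))\frac{\varphi(q_1)}{q_1}.$$
Now (1.3) gives $S(w)=S(\Lambda_q)+O(z^{-1/3})$. Note that $q$ is squarefree and contains every prime factor of $Q$.

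Next let $q$ be any such modulus with $H^{C_1}\le q\le\exp(O(\log^{1/5}N))$, where $C_1$ is large. Take $M_0=q^\kappa$, with $\kappa$ so small that $Q_M\le q^{1/2}$. Put $q'=(q,Q_M)$ and $q_1=q/q'$. With $\mu$ the Möbius function,
$$\Lambda_q-\Lambda_{q'}=\Lambda_{q'}\frac{q_1}{\varphi(q_1)}\sum_{m\mid q_1}\mu(m)\Big(1_{m\mid n}-\frac1m\Big).$$
Use (1.3) for $m\le M^4$ and the trivial bound $2/m$ otherwise. The divisor bound gives $S(\Lambda_q)=S(\Lambda_{q'})+O(q^{-2\kappa})$.

Since $q'\le q^{1/2}$, iteration leads to a modulus $q<H^{C_1}$, with total error $O(H^{-2})$. For this $q$ apply Theorem 1.1 on each class modulo $qQ$. The mean of $\Lambda_q$ on the class $b\bmod Q$ is $\Lambda_Q(b)$, and the proposition follows. ∎

In particular, $\sum_{n\le N}w(n)\ll N$.

## 2. Exponential sums along a generalized power sum depend on a small family of affine forms

Fix an integer-valued generalized power sum $a$. Listing its brackets from the inside out, we get sequences
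$$m_i(n)=[P_i(n;m_1(n),\dots,m_{i-1}(n))],\qquad i=1,\dots,k,$$
with $a=m_k$. Each $P_i$ is a polynomial in the $m$'s whose coefficients are power sums in $n$. Define $\Phi_n:\mathbb R^k\to\mathbb R^k$ by
$$\Phi_n(x)_i=x_i-P_i(n;x_1,\dots,x_{i-1}).$$
Then $m(n)$ is the unique integer point that $\Phi_n$ maps into $(-1,0]^k$.

Fix a smooth compactly supported $W\ge0$ on $\mathbb R^k$. For real $N\ge1$ consider the following measure on $\mathbb Z$ and its transform:
$$\mu_N=\frac1N\sum_{n\le N}w(n)\sum_{m\in\mathbb Z^k}W(\Phi_n(m))\,\delta_{m_k},\qquad\hat\mu_N(\xi)=\sum_x\mu_N(x)e(\xi x).$$
It has mass $O(1)$ and is supported in $|x|\ll N^{O(1)}$. Constants may now depend on $a$ and $W$.

Give the variables $x_1,\dots,x_{k+1}$ increasing positive integer weights $d_i$, so that $P_i$ has weighted degree less than $d_i$. Let $G$ be the group of maps $x\mapsto(x_i+Q_i(x))_i$ of $\mathbb R^{k+1}$ in which $Q_i$ is a polynomial of weighted degree less than $d_i$. This is a unipotent group, and the maps with integer coefficients form a lattice $\Gamma$. The maps that change only $x_{k+1}$ form an abelian normal subgroup, with Lie algebra $\mathfrak v$.

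Regard $\Phi_n$ as an element of $G$ fixing $x_{k+1}$. Let $S_\xi\in\exp\mathfrak v$ add $\xi x_k$ to $x_{k+1}$. Choose a smooth compactly supported $\upsilon$ whose integer translates sum to 1, and put
$$\tilde W(x)=W(x_1,\dots,x_k)\,\upsilon(x_{k+1})e(x_{k+1}),\qquad F(g\Gamma)=\sum_{m\in\mathbb Z^{k+1}}\tilde W(g(m)).$$
Then $F$ is smooth on $G/\Gamma$, and
$$\hat\mu_N(\xi)=\frac1N\sum_{n\le N}w(n)F(\Phi_0S_\xi\,g(n,\xi)\Gamma),\qquad g(n,\xi)=S_\xi^{-1}\Phi_0^{-1}\Phi_nS_\xi.\tag{2.1}$$
Since $\mathfrak v$ is an abelian ideal,
$$\log g(n,\xi)=\sum_{c>0}n^c(Y_c+\xi V_c),\qquad V_c\in\mathfrak v.\tag{2.2}$$

Let $\mathbf y$ be the finite list of coordinates of the $Y_c$ and $V_c$. Let $\mathcal A(D,H)$ be the set of values at $\mathbf y$ of the integer polynomials of degree at most $D$ whose coefficients have total modulus at most $H$.

**Theorem 2.1.** *There are a finite set $\mathcal D\subset(0,\infty)$ and an integer $B$ with the following property. Let $s\ge2$, $H=2^{Bs}$ and $\mathcal A_s=\mathcal A(B,H)$. Let $\lg N,\lg N'\ge s^B$, and let $\xi,\xi'\in[-1,2]$ with $|\xi-\xi'|\le1/H$. Suppose that for all $c\in\mathcal D$ and $\alpha,\beta\in\mathcal A_s$ the numbers*
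$$N^c(\alpha+\beta\xi)\qquad\text{and}\qquad N'^c(\alpha+\beta\xi')$$
*either differ by at most $1/H$ or both exceed $H$ in modulus. Then $|\hat\mu_N(\xi)-\hat\mu_{N'}(\xi')|\ll2^{-s}$.*

We call the triples $(c,\alpha,\beta)$ the *tests* of level $s$.

**Proof.** For $l=0,1,\dots$ we construct the following data, with $2^s\le H_l\le2^{O(s)}$ and constants independent of $B$:

* an $H_l$-rational subgroup $G_l$ of codimension $l$, and an $H_l$-rational sequence $\gamma_l$;
* a family $g_l(n,\zeta)$ in $G_l$ of the form (2.2), whose vectors $Y_c,V_c$ have coordinates in $Q^{-1}\mathcal A(O(1),H_l)$ for an integer $Q\le H_l$;
* a function $F_l(t,x)$, Lipschitz in $x$ and Hölder in $t\in[0,1]$, with norms at most $H_l$.

They will satisfy
$$\hat\mu_N(\xi)=\frac1N\sum_{n\le N}w(n)F_l\big(n/N,\;g_l(n,\xi)\gamma_l(n)\Gamma\big)+O(2^{-s}),$$
and the same formula, with the same data, for $(N',\xi')$. For $l=0$ this is (2.1).

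Suppose that $g_l(\cdot,\xi)$ at scale $N$ and $g_l(\cdot,\xi')$ at scale $N'$ are both $H_l^C$-irrational in $G_l$, for a large constant $C$. Let $Q'$ be the period of $\gamma_l(n)\Gamma$. By Proposition 1.3, applied on short intervals, both sums equal
$$\int_0^1\mathbb E_{b\bmod Q'}\,w_{Q'}(b)\int_{G_l\gamma_l(b)\Gamma}F_l(t,\cdot)\,dt+O(2^{-s}),$$
and we are done.

Otherwise, by symmetry, $\eta(g_l(\cdot,\xi))$ is $H_l^C$-major at scale $N$ for a character $\eta$ of height at most $H_l^C$. Let $\psi$ be its integer part, whose coefficients are $H_l^{O(1)}$. Write
$$\eta(g_l(n,\zeta))-\psi(n)=\phi(n,\zeta)=\sum_cn^c\ell_c(\zeta).$$
If $B$ is large, then $Q\ell_c(\zeta)=\alpha+\beta\zeta$ with $\alpha,\beta\in\mathcal A_s$, and $N^c|Q\ell_c(\xi)|\le H_l^{O(1)}<H$. The hypothesis therefore gives
$$\phi(tN,\xi)-\phi(tN',\xi')\ll1/H\qquad(0\le t\le1).\tag{2.3}$$

Apply (1.1), taking $X\in\mathfrak v$ if $\eta$ does not vanish on $\log G_l\cap\mathfrak v$. If it does vanish there, then $\phi$ is independent of $\zeta$. In both cases the Campbell–Hausdorff formula shows that $g_{l+1}=\exp(-\phi X)g_l\exp(-\psi X)$ again has the form (2.2). Put
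$$\gamma_{l+1}=\exp(\psi X)\gamma_l,\qquad F_{l+1}(t,x)=F_l\big(t,\exp(\phi(tN,\xi)X)x\big).$$
By (2.3), this function also serves for $(N',\xi')$ when $B$ is large. The process ends after at most $\dim G$ steps, and all exponents that occur lie in a fixed finite set $\mathcal D$. ∎

The next lemma will let us remove the smooth weight. Let $Z_\varepsilon$ be the set of $n$ with $\Phi_n(m(n))\notin[-1+\varepsilon,0]^k$.

**Lemma 2.2.** *For $v=1$ and for $v=\Lambda$,*
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}\frac1N\sum_{n\le N,\ n\in Z_\varepsilon}v(n)=0.$$

**Proof.** Apply (1.1) with $\phi=0$ for as long as some character turns the sequence into a polynomial with rational coefficients. We get $\Phi_n=\Phi_0g'(n)\gamma(n)$, with $\gamma$ rational and $g'$ in a rational subgroup $G'$. For each $M$, the sequence $g'$ is $M$-irrational in $G'$ at all large scales. By Proposition 1.3 and (1.2), on each residue class modulo the period of $\gamma(n)\Gamma$, the $v$-weighted distribution of $\Phi_n\Gamma$ tends to a multiple of Haar measure on a manifold $\Phi_0G'x$.

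Let $\Omega_\varepsilon=\big((-1,0]^k\setminus[-1+\varepsilon,0]^k\big)\times(-1,0]$ and $F_\varepsilon(g\Gamma)=\sum_m1_{\Omega_\varepsilon}(g(m))$. Then $1_{Z_\varepsilon}(n)=F_\varepsilon(\Phi_n\Gamma)$. On each of our manifolds $F_\varepsilon$ is locally a finite sum of indicators of semialgebraic sets, so it is Riemann integrable. Since $F_\varepsilon\le1$ and $F_\varepsilon\downarrow0$ pointwise, its integrals tend to 0. ∎

## 3. The multipliers change at few times, and the averages converge almost everywhere

**Lemma 3.1.** *Let $D\ge1$ and $H\ge2$. The numbers $\lg|z|$, where $z\ne0$ is a quotient of two elements of $\mathcal A(D,H)$, lie in $(2D)^{O(1)}$ intervals of length $(2D)^{O(1)}\lg H$.*

**Proof.** The elements of $\mathcal A(D,H)$ are the numbers $\mathbf k\cdot\mathbf z$. Here $\mathbf z$ lists the $M\le(2D)^{O(1)}$ monomials in $\mathbf y$, and $\mathbf k\in\mathbb Z^M$ has $\ell^1$ norm at most $H$. Among these vectors choose successively $\mathbf k_i$ outside the span of the earlier ones with $|\mathbf k_i\cdot\mathbf z|$ least.

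Given $\mathbf k\ne0$, let $i$ be least with $\mathbf k\in\operatorname{span}(\mathbf k_1,\dots,\mathbf k_i)$. Minimality and Cramer's rule give
$$|\mathbf k_i\cdot\mathbf z|\le|\mathbf k\cdot\mathbf z|\le MH^M|\mathbf k_i\cdot\mathbf z|.$$
So the logarithms of the nonzero elements lie in $M$ intervals of length $\lg(MH^M)$. Take differences. ∎

Fix $N_0\in[1,2)$, and write $N_j=2^jN_0$ and $\mu_j=\mu_{N_j}$ for $j\ge0$. Put $U=U_s=2^{s^{B'}}$. We take $B'$ so large that $U$ exceeds $H^3$ times the number of tests, that $U\ge2^c$ for $c\in\mathcal D$, and that $\mu_N$ is supported in $[-U/2,U/2]$ when $\lg N\le s^B$.

Let $E_s(\xi)$ be the set of $j\ge0$ such that either $j<s^B$, or
$$U^{-2}\le N_j^c|\alpha+\beta\xi|\le U^2\quad\text{for some test.}$$
By Theorem 2.1,
$$|\hat\mu_j(\xi)-\hat\mu_{j'}(\xi)|\ll2^{-s}\qquad\text{if }[j,j']\cap E_s(\xi)=\emptyset.\tag{3.1}$$

Let $\Theta_s\subset\mathbb R/\mathbb Z$ consist of the quotients $-\alpha/\beta\in[-2,2]$ with $\alpha,\beta\in\mathcal A_s$, reduced modulo 1. Then $0\in\Theta_s$ and $|\Theta_s|\le2^{O(s)}$. Put
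$$\kappa_s(\xi)=\big[\lg(1/\operatorname{dist}(\xi,\Theta_s))\big]\in\mathbb N\cup\{\infty\}.$$
A *clock* of level $s$ is a nondecreasing function of $\kappa_s(\xi)$ with values in $\mathbb Z\cup\{\infty\}$. Constants are clocks.

**Lemma 3.2.** *There are $s^{O(1)}$ clocks of level $s$ whose values at $\xi$ cover $E_s(\xi)$, for every $\xi\in[0,1)$.*

**Proof.** Let $\theta$ be a point of $\Theta_s+\mathbb Z$ nearest to $\xi$, and let $\rho=|\xi-\theta|\le1/2$. Consider a test.

If $\beta=0$ or $|\xi+\alpha/\beta|>2\rho$, then $|\alpha+\beta\xi|$ is within a factor 2 of $|\alpha+\beta\theta|$. The latter is a quotient of elements of $\mathcal A(2B,O(H^2))$. By Lemma 3.1, the corresponding $j$ lie in a fixed set of $s^{O(1)}$ integers.

Otherwise $-\alpha/\beta$ represents a point of $\Theta_s$, and $\rho\le|\xi+\alpha/\beta|\le2\rho$. So $|\alpha+\beta\xi|\asymp|\beta|2^{-\kappa_s(\xi)}$. By Lemma 3.1 applied to $\beta$, the corresponding $j$ have the form $[\kappa_s(\xi)/c]+b$, with $b$ in a fixed set of $s^{O(1)}$ integers. ∎

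Let $T$ be an invertible measure preserving transformation of a $\sigma$-finite space. Define $M(T)$ by the spectral theorem, so that $e(\xi)$ corresponds to $f\mapsto f\circ T$. Bourgain's multi-frequency inequality [Bo, Lemma 4.1] says that for any $K$-element set $\Theta\subset\mathbb R/\mathbb Z$, with no separation assumption,
$$\Big\|\sup_l\big|1_{\{\operatorname{dist}(\cdot,\Theta)\le2^{-l}\}}(T)f\big|\Big\|_2\ll\lg^2(2K)\,\|f\|_2.\tag{3.2}$$

It is proved there for the shift on $\mathbb Z$. To transfer it, convolve the multipliers with Fejér kernels, which preserves the bound, apply Calderón's principle, and pass to the limit. The limit differs from the required multiplier only at endpoints of arcs. These are distinct for different $l$, so a square function controls the difference.

**Proposition 3.3.** *Let $s_0\ge2$, and let $M_j$, $j\ge0$, be Borel functions on $[0,1)$ with $|M_j|\ll2^{-s_0}$. Suppose that for each $s\ge s_0$ there are $s^{O(1)}$ clocks, of levels at most $s$, such that $|M_j(\xi)-M_{j'}(\xi)|\ll2^{-s}$ whenever $[j,j']$ contains none of their values at $\xi$. Then for $f\in L^2$ the sequence $M_j(T)f$ converges almost everywhere, and*
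$$\big\|\sup_j|M_j(T)f|\big\|_2\ll2^{-s_0/2}\|f\|_2.$$

**Proof.** We may assume that the families of clocks increase with $s$. Let $\mathcal T_s$ consist of the constant 0 and of $\tau$ and $\tau+1$ for each clock $\tau$ in the $s$-th family. Put $M^s_j(\xi)=M_i(\xi)$, where $i$ is the largest value at $\xi$ of a member of $\mathcal T_s$ that does not exceed $j$. Then $|M_j-M_j^s|\ll2^{-s}$.

With $M^{s_0-1}=0$ we have $M_j=\sum_{s\ge s_0}(M^s_j-M_j^{s-1})$. The $s$-th difference is $O(2^{-s})$, and as a function of $j$ it jumps only at the values of $\mathcal T_s$. Hence
$$M_j^s-M_j^{s-1}=\sum_{\tau\in\mathcal T_s}b_\tau1_{\{\tau\le j\}},\qquad|b_\tau(\xi)|\ll2^{-s}.$$
The sets $\{\tau>j\}$ are of the kind appearing in (3.2), or limits of such sets. So $\sup_j|1_{\{\tau\le j\}}(T)h|$ has norm $O(s^2\|h\|_2)$.

The sequence $1_{\{\tau\le j\}}(T)h$ is eventually constant if $\tau$ takes finitely many values on a set carrying the spectral measure of $h$. Such $h$ are dense, so the sequence converges almost everywhere for all $h$. Since $\sum_{s\ge s_0}s^{O(1)}2^{-s}\ll2^{-s_0/2}$, both assertions follow. ∎

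By (3.1) and Lemma 3.2 we obtain:

**Corollary 3.4.** *For $f\in L^2$, the sequence $\hat\mu_j(T)f$ converges almost everywhere.*

## 4. The maximal inequality holds for all $p>1$

In this section we work on $\mathbb Z$ and prove:

**Theorem 4.1.** *For all $p>1$, $\ \|\sup_j|\mu_j*f|\|_p\ll_p\|f\|_p$.*

We first cut $\mu_j$ into pieces of a definite size. Let $\omega\ge0$ be smooth, even and supported in $1/2<|x|<2$, with $\sum_{b\in\mathbb Z}\omega(x/2^b)=1$ for $x\ne0$. Write $\omega(x)=\int\check\omega(u)e(ux)\,du$, so that $\int\check\omega=0$. For real $r$ put $\sigma_{j,r}=\omega(\cdot/2^r)\mu_j$. Then
$$\hat\sigma_{j,r}(\xi)=\int_{|u|\le2^s}\hat\mu_j(\xi+2^{-r}u)\check\omega(u)\,du+O(2^{-s}).\tag{4.1}$$
A *line* is a pair $(c,b)\in\mathcal D\times\mathbb Z$. For a given line we write $r_j=b+c\lg N_j$ and $\sigma_j=\sigma_{j,r_j}$. All estimates are uniform in the line.

**Lemma 4.2.** *Let $s\ge2$, $U=U_s$ and $\xi\in[0,1)$.*

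(i) *If $2^r>U$ and no test has $U^{-1}<N_j^c|\beta|2^{-r}<U$, then $\sigma_{j,r}$ has mass $O(2^{-s})$.*

(ii) *If $\operatorname{dist}(\xi,\Theta_s)>U^32^{-r}$, then $|\hat\sigma_{j,r}(\xi)|\ll2^{-s}$.*

(iii) *For each line there is a set $E'_s$ of $s^{O(1)}$ integers such that $|\hat\sigma_j(\xi)-\hat\sigma_{j'}(\xi)|\ll2^{-s}$ whenever $[j,j']$ misses $E_s(\xi)\cup E'_s$.*

**Proof.** In (i) and (ii) we have $2^r>U$. We may assume $\lg N_j\ge s^B$, since otherwise $\sigma_{j,r}=0$. The value of a test at $\xi+2^{-r}u$ is $X+uY$, where
$$X=N_j^c(\alpha+\beta\xi),\qquad Y=N_j^c\beta2^{-r}.$$
If $|Y|\le1/U$, this varies by at most $1/H$ over $|u|\le2^s$. If $|Y|\ge U$, it exceeds $H$ in modulus outside an interval of length $2H/U$. These intervals have total length $O(2^{-s})$.

So in case (i), Theorem 2.1 shows that outside these intervals $\hat\mu_j(\xi+2^{-r}u)$ is within $O(2^{-s})$ of a constant. Now use (4.1) at $\xi=0$.

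In case (ii) every test has $|X|\ge U^3|Y|$. So either $|Y|\le1/U$, or $|X+uY|>H$ for all $|u|\le2^s$. The same argument applies.

For (iii), let $E_s'$ consist of those $j$ for which $|r_j|\le\lg U$, or for which $U^{-1}\le|Y|\le U$ for some test whose exponent differs from that of the line. By Lemma 3.1, $|E_s'|\le s^{O(1)}$. If $[j,j']$ misses $E_s(\xi)\cup E_s'$, then either both pieces vanish or $2^{r_j},2^{r_{j'}}>U$.

In the second case consider a test. Its two values of $|Y|$ are equal, both below $1/U$, or both above $U$. If $|Y|\ge U$, then $|X+uY|>H$ at both ends, outside intervals as above. If $|Y|<U$, then either both values of $|X|$ exceed $U^2$, and $|X+uY|>H$ at both ends, or both are below $U^{-2}$, and the two values of $X+uY$ differ by at most $1/H$. Apply Theorem 2.1 and (4.1). ∎

We need cutoffs to the arcs in (ii). Put $\rho=U_s^32^{-r}$ and $K=|\Theta_s|$. If $\rho\ge1/2$, let $\chi_{s,r}=\delta_0$. Otherwise let $\hat\chi_{s,r}$ be the indicator of the $2\rho$-neighborhood of $\Theta_s$, convolved with a fixed smooth probability density scaled to $[-\rho,\rho]$.

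Then $0\le\hat\chi_{s,r}\le1$. This function equals 1 within distance $\rho$ of $\Theta_s$ and vanishes at distance $3\rho$ or more. The kernel is a Schwartz function of $\rho x$ times the integral of $e(-x\xi)$ over that neighborhood. Hence
$$\|\chi_{s,r}\|_1\ll K,\qquad\|\chi_{s,r}(\cdot+y)-\chi_{s,r}\|_1\ll K\Big(\max_{\theta\in\Theta_s}\|\theta y\|+\rho|y|\Big).\tag{4.2}$$

The next lemma adapts the argument of [Bo, Section 7]. Lemma 3.1 takes the place of the common denominators used there.

**Lemma 4.3.** *Let $p>1$, and let $\mathcal J$ be a set of at most $J$ indices, $J\ge2$. Then for $h\ge0$ and $\lambda>0$,*
$$\Big|\Big\{\sup_{j\in\mathcal J}\sigma_j*h>\lambda\Big\}\Big|\ll_p(2\lg J)^{O_p(1)}\lambda^{-p}\|h\|_p^p.$$

**Proof.** Let $Z$ be a finite subset of the level set. Partition it into sets $Z_j$ on which $\sigma_j*h>\lambda$. Put $h_j=\tilde\sigma_j*1_{Z_j}$, where $\tilde\sigma_j(x)=\sigma_j(-x)$. Then $0\le h_j\ll1$ and $\lambda|Z|\le\langle h,\sum h_j\rangle$. By Hölder's inequality it suffices to prove, for every integer $k\ge1$, that
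$$\Big\|\sum_jh_j\Big\|_k^k\ll_k(2\lg J)^{O_k(1)}|Z|.\tag{4.3}$$
This is clear for $k=1$, and we use induction.

Choose $s_2\le\dots\le s_k$, all $O_k(\lg J)$, with $2^{-s_l}\prod_{2\le i<l}|\Theta_{s_i}|\le J^{-k}$. Put $\Theta=\Theta_{s_2}+\dots+\Theta_{s_k}$. By Lemma 3.1, the set
$$E'_{s_2}\cup\bigcup_{\theta\in\Theta}E_{s_2}(\theta)$$
has $(2\lg J)^{O(1)}$ elements. So $\mathcal J$ is a union of $(2\lg J)^{O(1)}$ classes of two kinds. Some are singletons, for which (4.3) is trivial. Each of the others lies in an interval missing this set, and its consecutive values of $r_j$ differ by at least $\lg(U_{s_k}^3J^k)$.

Consider a class of the second kind. Let $j_0$ be its least element and $\Sigma$ the sum of its $h_j$. Then
$$\|\Sigma\|_k^k\ll\|\Sigma^{k-1}\|_1+\sum_{j_1<\dots<j_k}\big\langle1_{Z_{j_1}},\ \sigma_{j_1}*(h_{j_2}\cdots h_{j_k})\big\rangle.\tag{4.4}$$
Let $h'_l=\chi_{s_l,r_{j_l}}*h_{j_l}$. By Lemma 4.2(ii) and (4.2),
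$$\|h_{j_l}-h_l'\|_2\ll2^{-s_l}|Z|^{1/2},\qquad\|h'_l\|_\infty\ll|\Theta_{s_l}|.$$
Replacing the factors in the order $l=2,\dots,k$ changes their product by $O(J^{-k}|Z|^{1/2})$ in $\ell^2$.

The spectrum of $h_2'\cdots h'_k$ lies within $O(U_{s_k}^32^{-r_{j_2}})$ of $\Theta$. The derivatives of $\hat\sigma_{j_0}$ and $\hat\sigma_{j_1}$ are $O(2^{r_{j_1}})$. So Lemma 4.2(iii) gives $|\hat\sigma_{j_1}-\hat\sigma_{j_0}|\ll J^{-k}$ on this spectrum.

We may thus replace $\sigma_{j_1}$ by $\sigma_{j_0}$ in every term of (4.4), with total error $O(|Z|)$. The resulting sum is at most $\langle1_Z,\sigma_{j_0}*\Sigma^{k-1}\rangle\ll\|\Sigma^{k-1}\|_1$. The induction hypothesis now gives (4.3). ∎

We next reduce a whole line to few indices. The bootstrap in $p$ is that of Nagel, Stein and Wainger [NSW].

**Proposition 4.4.** *Suppose that Theorem 4.1 holds for an exponent $p_1\le\infty$, and let $1/p=1/2+1/(2p_1)$. Then for every line, every finite $E\subset\mathbb Z$ and $0<\lambda\le1/2$,*
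$$\big|\{\sup_j\sigma_j*1_E>\lambda\}\big|\ll\lambda^{-p}\lg^{O(1)}(2/\lambda)\,|E|.$$

**Proof.** Let $f=1_E$. Choose $s$ with $2^{-s}$ comparable to a small multiple of $\lambda^2$. Put $\Theta=\Theta_s$ and $K=|\Theta|$, and choose an integer $L\le s^{O(1)}$ with $2^L\ge2^sKU_s^3$.

Take the dyadic grid of $\mathbb Z$ and a partition of $(\mathbb R/\mathbb Z)^\Theta$ into cubes of side $2^{-L}$. Translate the first by a random 2-adic integer and the second by a random point of the torus. Say that $x,x'$ are in the same atom of level $l>0$ if they lie in the same grid interval of length $2^l$ and the points $(\theta x)_\theta$, $(\theta x')_\theta$ lie in the same cube. Atoms of level $l\le0$ are points.

This is a random filtration whose law is translation invariant. So the mean of its $l$-th conditional expectation is convolution with a probability measure $\nu_l$. Put $\nu^*f=\sup_l\nu_l*|f|$. The inequalities of Doob and Burkholder, averaged over the filtration, give for $1<p<\infty$ and every $f\in\ell^p$
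$$\|\nu^*f\|_p+\Big\|\Big(\sum_l|(\nu_l-\nu_{l+1})*f|^2\Big)^{1/2}\Big\|_p\ll_p\|f\|_p.\tag{4.5}$$
Points $y\ne0$ in the support of $\nu_l$ satisfy $|y|<2^l$ and $\|\theta y\|\le2^{-L}$ for all $\theta\in\Theta$. For $f=1_E$, estimating the probability that two points lie in different atoms gives
$$|\nu_l*f(x)-\nu_l*f(x')|\le2^{-l}|x-x'|+2^L\sum_{\theta\in\Theta}\|\theta(x-x')\|.\tag{4.6}$$

With $l_j=[r_j]$, write $\sigma_j*f=I_j+II_j+III_j$, where
$$I_j=(\delta_0-\nu_{l_j-L})*\sigma_j*f,$$
$$II_j=\sigma_j*(\nu_{l_j-L}-\nu_{l_j+L})*f,$$
$$III_j=\sigma_j*\nu_{l_j+L}*f.$$

*The first term.* Let $\chi_j=\chi_{s,r_j}$ and $e_j=\sigma_j-\chi_j*\sigma_j$. By Lemma 4.2(ii), $|\hat e_j|\ll2^{-s}$. The factor $1-\hat\chi_j(\xi)$ is 0 when $r_j<\kappa_s(\xi)-4\lg U_s$, and is 1 when $r_j>\kappa_s(\xi)+4\lg U_s$. The remaining $j$ are covered by $s^{O(1)}$ clocks. By Lemmas 3.2 and 4.2(iii), Proposition 3.3 applies to $\hat e_j$. Thus $e^*=\sup_j|e_j*f|$ satisfies $\|e^*\|_2\ll\lambda|E|^{1/2}$.

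By (4.2), $\|(\delta_0-\nu_{l_j-L})*\chi_j\|_1\ll2^{-s}$. Hence
$$\sup_j|I_j|\le e^*+\nu^*e^*+O(2^{-s}),$$
and this exceeds $\lambda/3$ at $O(|E|)$ points.

*The second term.* The map $(h_j)\mapsto(\sigma_j*h_j)$ is bounded on $\ell^1(\ell^1)$. Since $\sigma_j\le\mu_j$, it is also bounded on $\ell^{p_1}(\ell^\infty)$. By interpolation it is bounded on $\ell^p(\ell^2)$. Each integer equals $l_j$ for $O(1)$ values of $j$, so (4.5) gives $\|\sup_j|II_j|\|_p\ll L|E|^{1/p}$.

*The third term.* Fix $x$ and $j$ with $\sigma_j\ne0$, and let $h=\nu_{l_j+L}*f$. Define a function on the torus by
$$\Psi(z)=\min\Big\{1,\ \min_{|t|\le2^{l_j+2}}\Big(h(x-t)+2^L\sum_\theta\|z_\theta-\theta t\|\Big)\Big\}.$$
Then $0\le\Psi\le1$, and $\Psi$ is $2^L$-Lipschitz in each variable. By (4.6), $h(x-t)=\Psi((\theta t)_\theta)+O(2^{-L})$ on the supports of all $\sigma_{j'}$ with $j'\le j$.

A Fejér mean of degree $R=2^{s^{O(1)}}$ in each variable approximates $\Psi$ uniformly within $2^{-s}$. It has at most $(2R+1)^K$ coefficients, each of modulus at most 1. Let $\Theta'$ be the set of sums $\sum n_\theta\theta$ modulo 1 with $|n_\theta|\le R$. Choose $s'\le2^{O(s)}$ with $2^{-s'}(2R+1)^K\le2^{-s}$.

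For a test of level $s'$ and $\theta'\in\Theta'$, the number $\alpha+\beta\theta'$ is a quotient of elements of $\mathcal A(D,H')$ with $D,\lg H'\le2^{O(s)}$. By Lemma 3.1, the set
$$E'_{s'}\cup\bigcup_{\theta'\in\Theta'}E_{s'}(\theta')$$
has $2^{O(s)}$ elements. Let $\mathcal J$ consist of these and of the first elements of the complementary intervals. It does not depend on $x$ or $j$, and $|\mathcal J|\le2^{O(s)}$.

By Lemma 4.2(iii) there is $j_0\le j$ in $\mathcal J$ with $|\hat\sigma_j-\hat\sigma_{j_0}|\ll2^{-s'}$ on $\Theta'$. So $\sigma_j*h(x)=\sigma_{j_0}*h(x)+O(2^{-s})$. Therefore
$$\sup_jIII_j\le\sup_{j_0\in\mathcal J}\sigma_{j_0}*\nu^*f+O(2^{-s}).$$
Lemma 4.3 and (4.5) complete the proof. ∎

**Proof of Theorem 4.1.** Let $p_1,p,E,\lambda$ be as in Proposition 4.4. Choose $s$ as in its proof and put $U=U_s$.

For given $j$ and $s'\ge s$, the hypothesis of Lemma 4.2(i) at level $s'$ fails for at most $s'^{O(1)}$ integers $r\ge0$. Every $r$ fails it when $s'$ is large. So the pieces $\sigma_{j,r}$, $r\in\mathbb N$, that satisfy it at level $s$ have total mass
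$$\ll\sum_{s'\ge s}s'^{O(1)}2^{-s'}\ll2^{-s/2}.$$
We may assume this is at most $\lambda/4$.

The other pieces with $2^r>U$ have $r$ within $\lg U$ of $c\lg N_j+\lg|\beta|$ for some test. Their sum is dominated by the sum of the $\sigma_j$ over the lines $(c,b)$ with $b$ within $\lg U+2$ of some $\lg|\beta|$. There are $s^{O(1)}$ such lines, and we apply Proposition 4.4 to each.

It remains to treat the restriction of $\mu_j$ to $[-2U,2U]$. Let $s'=s+\lg U$. Outside a set of $\xi$ of measure $O(2^{-s'})$ we have $\kappa_{s'}(\xi)\ll s'$. By Lemma 3.2, for these $\xi$ the sets $E_{s'}(\xi)$ lie in one set of $s^{O(1)}$ integers. By (3.1) there is therefore a set $\mathcal J$ of $s^{O(1)}$ indices such that every $j$ has a $j_0\in\mathcal J$ with $\int|\hat\mu_j-\hat\mu_{j_0}|\ll2^{-s'}$. Then
$$\sum_{|x|\le2U}|\mu_j(x)-\mu_{j_0}(x)|\ll2^{-s}.$$
So this part contributes at most $\sum_{j_0\in\mathcal J}\mu_{j_0}*1_E+O(2^{-s})$, to which we apply Markov's inequality. Altogether,
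$$\big|\{\sup_j\mu_j*1_E>\lambda\}\big|\ll\lambda^{-p}\lg^{O(1)}(2/\lambda)\,|E|.$$

The maximal function of $1_E$ is $O(1)$. We thus have restricted weak type, and by Marcinkiewicz interpolation strong type, at every exponent greater than $p$. Starting from $p_1=\infty$ and iterating, we reach all exponents greater than 1. ∎

## 5. Removing the smooth weights

**Proof of Theorem 0.2.** Let $\mu_N^\Lambda$ be defined like $\mu_N$, with $\Lambda$ in place of $w$. Take $w=\Lambda^\sharp$. By (1.2) and (2.1),
$$\sup_\xi|\hat\mu^\Lambda_{N_j}(\xi)-\hat\mu_{N_j}(\xi)|\ll_A(1+j)^{-A}\qquad\text{for every }A.$$
Both measures have bounded mass. By interpolation, the operator norms of their differences on $L^p$, $1<p<\infty$, are summable in $j$. Hence Corollary 3.4 and Theorem 4.1 also hold for the weight $\Lambda$.

Let $v$ be 1 or $\Lambda$, and put
$$A_Nf(x)=\frac1N\sum_{n\le N}v(n)f(T^{a(n)}x).$$
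Choose $W\ge1$ on $[-1,0]^k$. Positivity, Theorem 4.1 and Calderón's transference principle give $\|\sup_N|A_Nf|\|_p\ll\|f\|_p$.

Now let $|f|\le1$ and $0<\varepsilon<1$. Take $W(x)=\prod_iW_1(x_i)$, where $0\le W_1\le1$ is smooth, equals 1 on $[-1+\varepsilon,0]$, and is supported in $(-1,\varepsilon)$. Let $A_N^\varepsilon f$ be the corresponding smoothed average with weight $v$. By Corollary 3.4 it converges almost everywhere along each sequence $2^jN_0$.

The limit does not depend on $N_0$, because Theorem 2.1 shows that $\hat\mu_N(\xi)$ converges as $N\to\infty$ for every $\xi$. Also, for $N\le N'\le2N$,
$$|A^\varepsilon_{N'}f-A_N^\varepsilon f|\ll N'/N-1+o(1).$$
Letting $N_0$ run over the rationals in $[1,2)$, we see that $A_N^\varepsilon f$ converges almost everywhere.

If $n\notin Z_\varepsilon$, induction on the coordinates shows that $m(n)$ is the only integer point with $W(\Phi_n(m))\ne0$, and its weight is 1. For any $n$ the total weight is at most $2^k$. By Lemma 2.2, $\limsup_N\|A_Nf-A_N^\varepsilon f\|_\infty$ tends to 0 with $\varepsilon$. So $A_Nf$ converges almost everywhere.

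For $v=1$ this concerns the first average in (0.1). For $v=\Lambda$, the prime number theorem and partial summation give the convergence of the second average for bounded $f$. They also bound its maximal function by a constant times $\sup_NA_N|f|$. The maximal inequalities extend almost everywhere convergence to all $f\in L^p$, and dominated convergence gives convergence in norm. ∎

## Bibliography

[BDDS] E. Bahnson, L. Daskalakis, A. Dohadwala and I. Shah, Pointwise ergodic theorems along fractional powers of primes, preprint.

[BL1] V. Bergelson and A. Leibman, Distribution of values of bounded generalized polynomials, *Acta Math.* **198** (2007), 155–230.

[BL2] V. Bergelson and A. Leibman, IP$^*_r$-recurrence and nilsystems, *Adv. Math.* **339** (2018), 642–656.

[BKQW] M. Boshernitzan, G. Kolesnik, A. Quas and M. Wierdl, Ergodic averaging sequences, *J. Anal. Math.* **95** (2005), 63–103.

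[Bo] J. Bourgain, Pointwise ergodic theorems for arithmetic sets, *Publ. Math. IHÉS* **69** (1989), 5–45.

[BM] Z. Buczolich and R. D. Mauldin, Divergent square averages, *Ann. of Math.* **171** (2010), 1479–1530.

[D] L. Daskalakis, Pointwise convergence of ergodic averages along quadratic bracket polynomials, arXiv:2510.27590.

[F] N. Frantzikinakis, Equidistribution of sparse sequences on nilmanifolds, *J. Anal. Math.* **109** (2009), 353–395.

[GT] B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, *Ann. of Math.* **175** (2012), 465–540.

[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, Amer. Math. Soc., 2004.

[L] Z. Liu, Norm convergence of generalized polynomial ergodic averages, arXiv:2612.02228.

[MSTT] K. Matomäki, X. Shao, T. Tao and J. Teräväinen, Higher uniformity of arithmetic functions in short intervals I. All intervals, *Forum Math. Pi* **11** (2023), e29.

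[NSW] A. Nagel, E. M. Stein and S. Wainger, Differentiation in lacunary directions, *Proc. Nat. Acad. Sci. USA* **75** (1978), 1060–1062.

[N] R. Nair, On polynomials in primes and J. Bourgain's circle method approach to ergodic theorems II, *Studia Math.* **105** (1993), 207–233.

[R] F. K. Richter, Uniform distribution in nilmanifolds along functions from a Hardy field, *J. Anal. Math.* **149** (2023), 421–483.

[W] M. Wierdl, Pointwise ergodic theorem along the prime numbers, *Israel J. Math.* **64** (1988), 315–336.
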